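# Almost everywhere convergence of rectangular Fourier sums along curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $L^p$ bounds, $1<p<\infty$, for the maximal rectangular partial sum of a multiple Fourier series whose corner moves along a monotone curve with a doubling property. In particular, $S_{N,N^2}f\to f$ almost everywhere for every $f\in L^p(\mathbb T^2)$ with $p>1$. This was known for $p\ge 2$.

## 1. Introduction

The rectangular partial sum of a function $f$ on $\mathbb T^d$, with corner $a\in[0,\infty)^d$, is
$$S_af(x)=\sum_{|n_1|\le a_1,\dots,|n_d|\le a_d}\widehat f(n)e^{2\pi i n\cdot x}.$$
On $\mathbb R^d$ the sum is replaced by an integral. A *curve* is a tuple $\gamma=(\gamma_1,\dots,\gamma_d)$ of increasing homeomorphisms of $[0,\infty)$. We study the inequality
$$\Big\|\sup_{t>0}|S_{\gamma(t)}f|\Big\|_p\le C\|f\|_p. \tag{1.1}$$

For $d=1$ this is the theorem of Carleson [1] and Hunt [9]. For $d\ge2$ the corners must be restricted, as Fefferman's divergence example [3] shows. If $\gamma$ is a ray, (1.1) holds for $1<p<\infty$ by work of Fefferman [4] and Sjölin [15]. Sjölin also treated double series with one lacunary index.

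For $p=2$, the argument of Tevzadze [16], Fefferman [4] and Sjölin [15] gives (1.1) for every curve. In the plane, one cuts $\widehat f$ along the curve and applies Carleson's theorem to each piece in a different variable. This fails for $p\ne2$ already on the parabola, since the cut is not an $L^p$ multiplier by the Kakeya argument of [5].

To our knowledge, almost everywhere convergence of $S_{N,N^2}f$ for $1<p<2$ has remained open since then. Prestini studied this problem in [12], [13], [14]. The closest result we know is [14], which treats the linearized maximal operator when $N(x)^2$ is a linear function of $x$.

The main theorem of this paper settles the problem, for a general class of curves in every dimension. Call $\gamma$ *admissible with constant $D$* if, for all $i,j$ and $0<t_1<t_2<t_3$ with
$$\gamma_i(t_3)\le2\gamma_i(t_1),\qquad \gamma_j(t_3)\le2\gamma_j(t_1),\qquad 2\gamma_i(t_2)=\gamma_i(t_1)+\gamma_i(t_3),$$
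we have
$$D^{-1}\le\frac{\gamma_j(t_3)-\gamma_j(t_2)}{\gamma_j(t_2)-\gamma_j(t_1)}\le D. \tag{1.2}$$

**Theorem 1.1.** *Let $d\ge1$, $1<p<\infty$, and let $\gamma$ be admissible with constant $D$. Then (1.1) holds, with $C$ depending only on $d,p,D$, for Schwartz functions on $\mathbb R^d$ and for all $f\in L^p(\mathbb T^d)$. For the latter, $S_{\gamma(t)}f\to f$ almost everywhere as $t\to\infty$.*

A $C^1$ curve is admissible if each slope $\gamma_j'/\gamma_i'$ changes by a bounded factor on every interval where neither $\gamma_i$ nor $\gamma_j$ more than doubles. So the theorem applies to $(t^{a_1},\dots,t^{a_d})$ for all $a_i>0$, and to $(t,e^{\sqrt t}-1)$. It also applies to every planar bi-Lipschitz graph. The range of $p$ is sharp, as it is for $d=1$. We do not treat arbitrary monotone curves: the proof uses (1.2) to compare an arc with its two halves.

The method has a parallel in bilinear multiplier theory. Chen, Hsu and Lin [2] handle a Lipschitz singular curve by anchoring tents on the curve and selecting them greedily. In place of straightness, they use that all coordinate projections order the curve in the same way, up to reversal [2, Lemma 6.3]. We use the same order property for the curve traced by the corner of the rectangle. Selection followed by a Bessel type count goes back to Fefferman [6] and Lacey and Thiele [10]. The new step is to use tents of every dimension from $1$ to $d$, and to show that crossing tents can be replaced by tents of higher dimension.

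## 2. Overview of the proof

Fix an admissible curve $\gamma$. Constants in $\lesssim$ depend only on $d$, $D$ and the Lebesgue exponents involved. Put $[d]=\{1,\dots,d\}$, and write $x=(x_A,x_{A^c})$ for $A\subseteq[d]$.

Extend each $\gamma_i$ to an odd function and set $\theta_i=\gamma_i^{-1}(\xi_i)$. Let $P_t^i$ be the Fourier multiplier on $\mathbb R^d$ with symbol $1_{\theta_i<t}$. Define
$$P_t^A=\prod_{i\in A}P_t^i,\qquad \mathcal C^Af=\sup_{t>0}|P_t^Af|.$$
The supremum is over rational $t$; this makes no difference when $\widehat f\in L^1$. We omit the superscript when $A=[d]$. Theorem 1.1 is reduced in Section 3 to the following statement.

**Proposition 2.1 (Bound of the Model Operator).** *For $1<p<\infty$ we have $\|\mathcal Cf\|_p\lesssim\|f\|_p$.*

We argue by induction on $d$. Deleting coordinates preserves admissibility, so by Fubini's theorem we may assume
$$\|\mathcal C^Af\|_p\lesssim\|f\|_p\qquad(A\subsetneq[d],\ 1<p<\infty). \tag{2.1}$$
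For $A=\varnothing$ this is trivial.

We use two outside results. The first is the case $r=3$, $p=2$ of the variation norm Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright [11]:
$$\bigg\|\sup_{a_0<\dots<a_m}\Big(\sum_k\Big|\int_{a_{k-1}}^{a_k}\widehat g(\xi)e^{2\pi ix\xi}\,d\xi\Big|^3\Big)^{1/3}\bigg\|_{L^2(\mathbb R)}\lesssim\|g\|_{L^2(\mathbb R)}. \tag{2.2}$$
The second is that the Hardy–Littlewood maximal operator and the Hilbert transform are bounded on $L^r(\mathbb R;\ell^q)$ for $1<r,q<\infty$; see [7], [8].

Let $M_i$ be the maximal operator in $x_i$. Put $\mathcal M_Ag=\sum_{B\subseteq A}(\prod_{i\in B}M_i)|g|$ and $\mathcal M=\mathcal M_{[d]}$.

**Arcs.** Starting from $t=1$ and moving in both directions, partition $(0,\infty)$ into half-open intervals, called *blocks*. On each block every $\gamma_i$ grows by a factor at most $2$, and at least one grows by exactly $2$. By monotone convergence we may restrict $t$ to finitely many blocks.

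Split each block into two children whose $\gamma_1$-images have equal length, and repeat this $n$ times. All the resulting intervals, including the blocks, are called *arcs*. Those of the last generation are *leaves*. No constant will depend on $n$ or on the number of blocks. If $\omega$ has parent $\hat\omega$, then (1.2) gives
$$\frac1{1+D}\le\frac{|\gamma_i(\omega)|}{|\gamma_i(\hat\omega)|}\le\frac D{1+D}\qquad(i\in[d]). \tag{2.3}$$
Let $\ell_i(\omega)$ be the power of two with $1\le\ell_i(\omega)|\gamma_i(\omega)|<2$. Two arcs are nested or disjoint, and
$$\omega'\subseteq\omega\quad\Longrightarrow\quad\ell_i(\omega')\ge\ell_i(\omega)\ \text{ for every }i. \tag{2.4}$$

**Cutoffs.** Fix a smooth nonincreasing $\Phi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Fix also $\vartheta\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. Let $p^i_\omega(\xi_i)$ and $\vartheta_\omega^i(\xi_i)$ be the values of $\Phi$ and $\vartheta$ at
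$$\frac{\xi_i-\inf\gamma_i(\omega)}{|\gamma_i(\omega)|}.$$
Let $P_\omega^A$ have symbol $\prod_{i\in A}p_\omega^i$. Note that $P^i_\omega$ is an average of the operators $P^i_s$ with $s\in\overline\omega$.

Let $W_\omega^A$ be convolution in the variables $x_A$ with $\prod_{i\in A}w_\omega^i(x_i)$, where
$$w^i_\omega(y)=\ell_i(\omega)^{-1}\big(1+|y|/\ell_i(\omega)\big)^{-d-2}.$$
Then $|W_\omega^Ag|\lesssim\mathcal M_Ag$. By (2.3), if $\sigma$ is $\omega$ or a child of $\omega$, then
$$\text{the kernels of }\vartheta^i_\omega\text{ and }\vartheta^i_\omega p^i_\sigma\text{ are }\lesssim w^i_\omega\text{ in modulus}. \tag{2.5}$$

**Oscillations.** Fix a Schwartz function $f$. For a permutation $\pi$ of $[d]$, let $\widehat{f_\pi}$ be the restriction of $\widehat f$ to
$$\Delta_\pi=\{\theta_{\pi(1)}<\dots<\theta_{\pi(d)}\}.$$
Then $f=\sum_\pi f_\pi$. This is the classical $L^2$ splitting. Define
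$$u^i_\omega=\sum_\pi\sup_{s,t\in\overline\omega}|P_t^if_\pi-P_s^if_\pi|.$$
The functions $f_\pi$ will be estimated only in $L^2$, and serve only to locate the tents. The oscillations control the error made in changing cutoffs.

**Proposition 2.2 (Approximation).** *Let $\sigma$ be $\omega$ or a child of $\omega$. Let $s\in\omega$ and $A\subseteq[d]$. Then*
$$|P_\sigma f-P_\sigma^AP_s^{A^c}f|\lesssim\sum_{i\notin A}\ \sum_{B\ni i}W^B_\omega u^i_\omega.$$

**Tents.** Let $A\ne\varnothing$. An *$A$-cell of $\omega$* is a dyadic box in $\mathbb R^A$ with side lengths $\ell_i(\omega)$. An *$A$-tent* is a pair $T=(R_T,\omega_T)$, where $R_T$ is an $A$-cell of the arc $\omega_T$.

An *$A$-forest* $\mathbf T$ assigns to each $x_{A^c}$ a set $\mathbf T(x_{A^c})$ of $A$-tents. We require $\{x_{A^c}:T\in\mathbf T(x_{A^c})\}$ to be measurable for each $T$. Put
$$N_{\mathbf T}(x)=\sum_{T\in\mathbf T(x_{A^c})}1_{R_T}(x_A),\qquad\|\mathbf T\|=\int_{\mathbb R^d}N_{\mathbf T}.$$
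We say that $\mathbf T$ *covers $\omega$ at $x$* if some $T\in\mathbf T(x_{A^c})$ has $x_A\in R_T$ and $\omega_T\subseteq\omega$. The definition and (2.4) give three facts.

- **(C1)** If $\omega$ is covered at $x$, so is every arc containing $\omega$.
- **(C2)** For fixed $x_{A^c}$, the set of $x_A$ at which $\omega$ is covered is a union of $A$-cells of $\omega$.
- **(C3)** A family of disjoint arcs covered at $x$ has at most $N_{\mathbf T}(x)$ members.

**Proposition 2.3 (Selection Algorithm).** *Let $v_\omega\ge0$ be measurable functions on $\mathbb R^d$. Suppose $\sum_{\omega\in\mathcal A}v_\omega\le U$ for every family $\mathcal A$ of disjoint arcs. For $A\ne\varnothing$ and $\delta>0$, there is an $A$-forest $\mathbf T$ with $\|\mathbf T\|\lesssim\delta^{-1}\|U\|_1$ that covers $\omega$ at $x$ whenever $W^A_\omega v_\omega(x)>\delta$.*

Together with (2.2), this shows that few tents suffice to cover all large oscillations.

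**Proposition 2.4 (Bessel Type Estimate).** *For $A\ne\varnothing$ and $K\ge1$, there are an $A$-forest $\mathbf T$ and a set $X$ with*
$$\|\mathbf T\|\lesssim K^2\|f\|_2^2,\qquad|X|\lesssim K^{-1}\|f\|_2^2,$$
*and with the following property. If $x\notin X$ and $\mathbf T$ does not cover $\omega$ at $x$, then $W_\omega^Au^i_\omega(x)\lesssim1$ for all $i$.*

The main difficulty is that one arc may be covered by tents in different directions, for instance by a horizontal and a vertical tent. The next proposition resolves this.

**Proposition 2.5 (Crossing of Tents).** *Let $\mathbf T$ be an $A$-forest, $\mathbf T'$ a $B$-forest, and $\delta>0$. There are an $(A\cup B)$-forest $\mathbf T''$ and a set $X$ with*
$$\|\mathbf T''\|\lesssim\delta^{-1}\|\mathbf T'\|,\qquad|X|\lesssim\delta\|\mathbf T\|,$$
*such that at each $x\notin X$, every arc covered by both $\mathbf T$ and $\mathbf T'$ is covered by $\mathbf T''$.*

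It remains to bound the approximations produced by the tents. For each tent $T$ fix a point $s_T\in\omega_T$. For an $A$-forest $\mathbf T$ define
$$\mathcal F_{\mathbf T}f(x)=\sup\Big\{|P_\sigma^AP_{s_T}^{A^c}f(x)|:\ T\in\mathbf T(x_{A^c}),\ x_A\in R_T,\ \omega_T\subseteq\hat\sigma\Big\}.$$
Here $\sigma$ ranges over arcs that are not blocks, and the empty supremum is $0$.

**Proposition 2.6 (Tent Estimate).** *Let $1<r<q<\infty$ and $1/r=1/r_1+1/q$. Then*
$$\|\mathcal F_{\mathbf T}f\|_r\lesssim\|f\|_r+\|f\|_{r_1}\|\mathbf T\|^{1/q}.$$

Since $q$ can be arbitrarily large, a forest of polynomial size costs an arbitrarily small power.

**Proposition 2.7 (Global Estimate).** *Let $\mathcal Gf=\sup_\omega|P_\omega f|$, where $\omega$ ranges over the blocks. Then $\|\mathcal Gf\|_r\lesssim\|f\|_r$ for $1<r<\infty$.*

## 3. Proof of Theorem 1.1

On $\mathbb R^d$, split $\widehat f$ into its restrictions to the $2^d$ orthants. These projections are bounded on $L^p$. After a reflection, each piece has spectrum in $[0,\infty)^d$, where $S_{\gamma(t)}=P_t$. So Proposition 2.1 gives (1.1).

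Now let $f$ be a trigonometric polynomial and $E$ a finite set of values of $t$. Increasing these values slightly, we may assume that no $\gamma_i(t)$ with $t\in E$ is an integer. This does not change the partial sums.

Choose a nonzero Schwartz function $\phi$ with compactly supported Fourier transform. For small $\varepsilon$ and all $t\in E$,
$$S_{\gamma(t)}\big(\phi(\varepsilon\,\cdot)f\big)=\phi(\varepsilon\,\cdot)\,S_{\gamma(t)}f.$$
For continuous periodic $h$ we have $\varepsilon^d\int|\phi(\varepsilon x)|^ph(x)\,dx\to\|\phi\|_p^p\int_{\mathbb T^d}h$. Hence (1.1) on $\mathbb R^d$ implies
$$\Big\|\max_{t\in E}|S_{\gamma(t)}f|\Big\|_{L^p(\mathbb T^d)}\lesssim\|f\|_{L^p(\mathbb T^d)}.$$
Density and monotone convergence give (1.1) on $\mathbb T^d$. Almost everywhere convergence follows, because it holds for trigonometric polynomials. ∎

## 4. Proof of Proposition 2.2: Approximation

We may assume $A\ne[d]$. Fix $\pi$. Let $k\in A^c$ be the index with $\theta_k=\max_{j\in A^c}\theta_j$ on $\Delta_\pi$, and put $a=\inf\omega$.

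On $\Delta_\pi$ the symbol of $P_s^{A^c}$ is $1_{\theta_k<s}$. If moreover $\theta_k<a$, then $p^j_\sigma=1$ for all $j\in A^c$. So on $\Delta_\pi$ the symbol of $P_\sigma-P_\sigma^AP_s^{A^c}$ equals
$$(p_\sigma^k-1_{\theta_k<a})\prod_{j\ne k}p_\sigma^j\;-\;(1_{\theta_k<s}-1_{\theta_k<a})\prod_{j\in A}p_\sigma^j.$$
Both terms have the form $\rho(\xi_k)\prod_{j\in J}p^j_\sigma$ with $k\notin J$. The function $\rho$ is supported where $\theta_k\in\overline\omega$. Applied to $f_\pi$, it gives a function bounded in modulus by $u_\omega^k$.

Consider $j\in J$ and a point of $\Delta_\pi$ with $\theta_k\in\overline\omega$.

- If $\theta_j>\theta_k$ on $\Delta_\pi$, then $\theta_j>a$. Hence $p_\sigma^j=\vartheta_\omega^jp_\sigma^j$ at this point.
- Otherwise $\theta_j<\sup\omega$. Hence $p_\sigma^j=1-\vartheta_\omega^j(1-p_\sigma^j)$ at this point.

Substitute these identities, expand the product, and use (2.5). Each term applied to $f_\pi$ is then bounded by a constant times
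$$\sum_{J'\subseteq J}W_\omega^{J'}u_\omega^k.$$

Finally, for $s',t'\in\overline\omega$, the multiplier $\vartheta^k_\omega$ leaves $(P_{t'}^k-P_{s'}^k)f_\pi$ unchanged. So $u_\omega^k\lesssim W_\omega^{\{k\}}u_\omega^k$. Insert this bound and sum over $\pi$. ∎

## 5. Proof of Proposition 2.3: Selection Algorithm

Fix $x_{A^c}$. For a cell $R$ and $k\ge0$, let $R^{(k)}$ be its concentric dilate by the odd factor $2^{k+1}+1$. If $R$ is the $A$-cell of $\omega$ containing $x_A$, the decay of the weights gives
$$W_\omega^Av_\omega(x)\lesssim\sum_{k\ge0}\frac{2^{-2k}}{|R^{(k)}|}\int_{R^{(k)}}v_\omega.$$
Thus there is $c=c(d)>0$ such that $W_\omega^Av_\omega(x)>\delta$ implies
$$\int_{R^{(k)}}v_\omega>c\,2^k\delta\,|R^{(k)}| \tag{5.1}$$
for some $k$. Call a tent $(R,\omega)$ *$k$-large* if (5.1) holds.

Fix $k$. Go through the finitely many arcs from the last generation to the first. For each arc, go through its cells in a fixed enumeration. Select $(R,\omega)$ if it is $k$-large and $R^{(k)}\times\omega$ is disjoint from the corresponding sets of all tents selected earlier. Each decision depends on countably many conditions that are measurable in $x_{A^c}$.

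The selected tents whose dilate contains a given point have disjoint arcs. Therefore
$$\sum_{\text{selected}}|R^{(k)}|\le\frac1{c\,2^k\delta}\int U\,dx_A. \tag{5.2}$$

Let $(R,\omega)$ be $k$-large. Then $R^{(k)}\times\omega$ meets $Q^{(k)}\times\omega'$ for some selected tent $(Q,\omega')$ of the same or a later generation. Hence $\omega'\subseteq\omega$. By (2.4), every side of $Q$ is at least as long as the corresponding side of $R$. So $R\subseteq3Q^{(k)}$.

For each $k$ and each selected $(Q,\omega')$, the box $3Q^{(k)}$ is a union of $A$-cells of $\omega'$. Put all these cells, paired with $\omega'$, into $\mathbf T(x_{A^c})$. This forest has the required covering property. Summing (5.2) in $k$ and integrating in $x_{A^c}$ gives the bound on $\|\mathbf T\|$. ∎

## 6. Proof of Proposition 2.4: Bessel Type Estimate

Let $V(x)$ be the sum over $i$ and $\pi$ of the $3$-variations of $t\mapsto P_t^if_\pi(x)$. Each $\gamma_i$ is monotone. So (2.2), Fubini's theorem and Plancherel's theorem give $\|V\|_2\lesssim\|f\|_2$. For every family $\mathcal A$ of disjoint arcs,
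$$\sum_{\omega\in\mathcal A}\sum_i(u^i_\omega)^3\le V^3.$$

Put $Z=V1_{\{V>K^2\}}$ and $X=\{\mathcal MZ>1\}$. Then
$$|X|\lesssim\|Z\|_{3/2}^{3/2}\le K^{-1}\|V\|_2^2.$$
Apply Proposition 2.3 with
$$v_\omega=1_{\{V\le K^2\}}\sum_i(u_\omega^i)^3,\qquad U=K^2V^2,\qquad\delta=1.$$
The resulting forest satisfies $\|\mathbf T\|\lesssim K^2\|f\|_2^2$. Since $u_\omega^i\le v_\omega^{1/3}+Z$, Hölder's inequality gives
$$W_\omega^Au_\omega^i\lesssim(W_\omega^Av_\omega)^{1/3}+\mathcal MZ.$$
The right side is at most $2$ at any $x\notin X$ where $\omega$ is not covered. ∎

## 7. Proof of Proposition 2.5: Crossing of Tents

Let $v_\omega(x)=1$ if $\mathbf T'$ covers $\omega$ at $x$, and $v_\omega(x)=0$ otherwise. By (C3), Proposition 2.3 applies with $U=N_{\mathbf T'}$ and the index set $A\cup B$. Let $\mathbf T''$ be the resulting forest. It satisfies $\|\mathbf T''\|\lesssim\delta^{-1}\|\mathbf T'\|$.

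Suppose $\mathbf T''$ does not cover $\omega$ at $x$. Then the average of $v_\omega$ over the $(A\cup B)$-cell of $\omega$ through $x$ is $\lesssim\delta$. By (C2), within that cell $v_\omega$ does not depend on the variables indexed by $B\setminus A$. Hence, if $Q$ is the $A$-cell of $\omega$ containing $x_A$,
$$\int_Qv_\omega(y,x_{A^c})\,dy\lesssim\delta|Q|. \tag{7.1}$$

Now fix $x_{A^c}$ and $T\in\mathbf T(x_{A^c})$. The arcs containing $\omega_T$ form a chain. For $x_A\in R_T$, let $\tau(x)$ be the largest arc of this chain that $\mathbf T''$ does not cover at $x$, if there is one. Define
$$X_T=\{x_A\in R_T:\ \tau(x)\text{ exists and }v_{\tau(x)}(x)=1\}.$$

By (C1) and (C2), the set $\{\tau=\omega\}$ is a union of $A$-cells of $\hat\omega$. If $\omega$ is a block, it is a union of $A$-cells of $\omega$. As $\omega$ runs through the chain, these cells form a disjoint family in $R_T$.

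By (2.3), each such cell $R$ lies in an $A$-cell $Q$ of $\omega$ with $|Q|\lesssim|R|$. So (7.1) gives $|X_T\cap R|\lesssim\delta|R|$. Summing over these cells,
$$|X_T|\lesssim\delta|R_T|.$$
Let $X$ be the set of $x$ with $x_A\in X_T$ for some $T\in\mathbf T(x_{A^c})$. Then $|X|\lesssim\delta\|\mathbf T\|$.

Suppose that $\omega$ is covered at $x$ by a tent $T$ of $\mathbf T$ and by $\mathbf T'$, but not by $\mathbf T''$. Then $\omega$ belongs to the chain of $T$, and $\omega\subseteq\tau(x)$. By (C1), $\mathbf T'$ covers $\tau(x)$ at $x$. Hence $x\in X$. ∎

## 8. Proof of Proposition 2.6: Tent Estimate

We start with a form of Cotlar's inequality.

**Lemma 8.1.** *Let $\sigma$ be $\omega$ or a child of $\omega$. Let $s\in\omega$ and $B\subseteq[d]$. Then*
$$|P_\sigma^Bg|\lesssim\sum_{B'\subseteq B}\mathcal M_BP_s^{B'}g.$$

*Proof.* The function $p_\sigma^i-1_{\theta_i<s}$ is supported where $\vartheta^i_\omega=1$. Hence
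$$p_\sigma^i=(1-\vartheta_\omega^i)1_{\theta_i<s}+\vartheta_\omega^ip_\sigma^i.$$
Multiply over $i\in B$ and use (2.5). ∎

Fix $x_{A^c}$. For $T\in\mathbf T(x_{A^c})$, define a function on $\mathbb R^A$ by
$$g_T=(P_{s_T}^{A^c}f)(\,\cdot\,,x_{A^c}).$$
Then $|g_T|\le\mathcal C^{A^c}f$ on this slice. Write $R_T=\prod_{i\in A}I_i$. For $B\subseteq A$, let $\chi_B$ be the indicator of the set where $x_i\notin3I_i$ for all $i\in B$. Inclusion and exclusion give
$$g_T=1_{3R_T}g_T-\sum_{\varnothing\ne B\subseteq A}(-1)^{|B|}\chi_Bg_T. \tag{8.1}$$
Let $x_A\in R_T$ and $\omega_T\subseteq\hat\sigma$.

We first treat the terms containing $\chi_B$. Two integrations by parts show that, away from the origin, the kernel of $P_\sigma^i$ is $O(|\gamma_i(\sigma)|^{-1}|y|^{-2})$. By (2.3),
$$|\gamma_i(\sigma)|\gtrsim|\gamma_i(\hat\sigma)|\ge|\gamma_i(\omega_T)|\ge|I_i|^{-1}.$$
So the kernel is $O(|I_i|\,|y|^{-2})$. This and Lemma 8.1 give, at $x$,
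$$|P_\sigma^A(\chi_Bg_T)|\lesssim\mathcal M_B\big(P_\sigma^{A\setminus B}g_T\big)\lesssim\sum_{B'\subseteq A\setminus B}\mathcal M_A\mathcal M_A\,\mathcal C^{B'\cup A^c}f.$$
The right side does not depend on $T$ or $\sigma$. Each set $B'\cup A^c$ misses $B$, so it is a proper subset of $[d]$. By (2.1), these terms contribute $\lesssim\|f\|_r$.

For the first term in (8.1), Lemma 8.1 gives
$$|P_\sigma^A(1_{3R_T}g_T)|\lesssim\sum_{B\subseteq A}\mathcal M_AP_{s_T}^B(1_{3R_T}g_T).$$
The right side does not depend on $\sigma$. We bound its supremum over $T$ by its $\ell^q$ norm.

Each $P^i_{s_T}$ is a Riesz projection conjugated by a modulation. So we may apply the $L^r(\ell^q)$ bounds for the maximal operator and the Hilbert transform, one variable at a time. They bound the $L^r(\mathbb R^A)$ norm of the supremum by a constant times
$$\Big\|\Big(\sum_T|1_{3R_T}g_T|^q\Big)^{1/q}\Big\|_{L^r(\mathbb R^A)}\le\big\|\widetilde N^{1/q}\,\mathcal C^{A^c}f\big\|_{L^r(\mathbb R^A)},$$
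where $\widetilde N=\sum_T1_{3R_T}$.

Take the $L^r$ norm in $x_{A^c}$ and apply Hölder's inequality. We have $\|\widetilde N\|_{L^1(\mathbb R^d)}\le3^d\|\mathbf T\|$. Also $A^c\ne[d]$, so (2.1) applies to $\mathcal C^{A^c}$. The contribution is therefore $\lesssim\|\mathbf T\|^{1/q}\|f\|_{r_1}$. ∎

## 9. Proof of Proposition 2.7: Global Estimate

Let $\omega$ be a block. Choose $i$ with $\gamma_i(\omega)=[a,2a)$ for some $a>0$. Put $\psi(\xi_i)=\vartheta(\xi_i/2a)$, which equals $1$ on $[0,2a]$. Then
$$p^i_\omega=(1-\psi)1_{\xi_i<0}+\psi p^i_\omega.$$
The kernels of $\psi$ and $\psi p_\omega^i$ are $\lesssim w_\omega^i$ in modulus. Apply Lemma 8.1 with $\sigma=\omega$ in the remaining variables. This yields
$$\mathcal Gf\lesssim\sum_i\ \sum_{B\not\ni i}\mathcal M\mathcal M\big(\mathcal C^BP_0^if+\mathcal C^Bf\big).$$
The claim follows from (2.1) and the $L^r$ boundedness of $P_0^i$. ∎

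## 10. Proof of Proposition 2.1: Bound of the Model Operator

Let $f$ be a Schwartz function and $K\ge1$. We have
$$u^i_\omega\le\int_{\theta_i\in\omega}|\widehat f(\xi)|\,d\xi.$$
By (2.3), we can therefore choose $n$ so large that $u_\omega^i\le1$ everywhere for every leaf $\omega$.

**Step 1: the forests.** We construct an $A$-forest $\mathbf T_A$ for each nonempty $A\subseteq[d]$, and a set $X$, such that
$$\|\mathbf T_A\|\lesssim K^{3^{|A|}}\|f\|_2^2,\qquad|X|\lesssim K^{-1}\|f\|_2^2. \tag{10.1}$$
At every $x\notin X$ they will have the following two properties.

- **(a)** If $\mathbf T_A$ does not cover $\omega$, then $W_\omega^Au_\omega^i(x)\lesssim1$ for all $i$.
- **(b)** If $\mathbf T_A$ and $\mathbf T_B$ both cover $\omega$, then so does $\mathbf T_{A\cup B}$.

We proceed by induction on $k=|A|$. Start with the forest given by Proposition 2.4. For each pair of proper subsets $B,B'$ of $A$ with $B\cup B'=A$, add the forest that Proposition 2.5 produces from $\mathbf T_B$ and $\mathbf T_{B'}$ with
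$$\delta=K^{-1-3^{k-1}}.$$
Let $\mathbf T_A$ be the union of these forests.

Each added forest has size $\lesssim K^{1+2\cdot3^{k-1}}\|f\|_2^2$. Each exceptional set has measure $\lesssim K^{-1}\|f\|_2^2$. Let $X$ be the union of all the exceptional sets. This gives (10.1), (a) and (b), since (b) is trivial when one index set contains the other.

**Step 2: a pointwise bound.** Fix $x\notin X$ and $t$ in one of our blocks. Let $\sigma$ be the largest arc containing $t$ that is either a leaf or covered at $x$ by none of the forests. In both cases
$$W_\sigma^Bu_\sigma^i(x)\lesssim1$$
for all $i$ and all $B\ne\varnothing$. Proposition 2.2, with $A=\varnothing$, $\omega=\sigma$ and $s=t$, gives
$$|P_tf(x)-P_\sigma f(x)|\lesssim1.$$
If $\sigma$ is a block, then $|P_\sigma f(x)|\le\mathcal Gf(x)$.

Otherwise $\omega=\hat\sigma$ is covered at $x$ by some forest. Let $A$ be the union of all $B$ for which $\mathbf T_B$ covers $\omega$ at $x$. By (b), $\mathbf T_A$ covers $\omega$ at $x$, say through the tent $T$. In particular $s_T\in\omega$.

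If $i\notin A$ and $B\ni i$, then $\mathbf T_B$ does not cover $\omega$ at $x$. So (a) gives $W_\omega^Bu_\omega^i(x)\lesssim1$. A second application of Proposition 2.2 yields
$$|P_\sigma f(x)-P_\sigma^AP_{s_T}^{A^c}f(x)|\lesssim1.$$
The subtracted term is at most $\mathcal F_{\mathbf T_A}f(x)$ in modulus. We have shown that, outside $X$,
$$\sup_t|P_tf|\le C_0+\mathcal Gf+\sum_{A\ne\varnothing}\mathcal F_{\mathbf T_A}f,$$
where $C_0$ depends only on $d$ and $D$.

Combine this with (10.1), Propositions 2.6 and 2.7, and Chebyshev's inequality. Then let the number of blocks tend to infinity. For $r,r_1,q$ as in Proposition 2.6, we obtain
$$|\{\mathcal Cf>2C_0\}|\lesssim K^{-1}\|f\|_2^2+\|f\|_r^r+\|f\|_{r_1}^r\big(K^{3^d}\|f\|_2^2\big)^{r/q}. \tag{10.2}$$

**Step 3: interpolation.** Suppose that $\|f\|_\infty\le1$ and $\|f\|_1\le m$, and let $\lambda>0$. Apply (10.2) to $2C_0f/\lambda$. Since $r/r_1+r/q=1$,
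$$|\{\mathcal Cf>\lambda\}|\lesssim m\Big[K^{-1}\lambda^{-2}+\lambda^{-r}\Big(1+\big(K^{3^d}\lambda^{-2}\big)^{r/q}\Big)\Big].$$
Fix $1<p<\infty$. Put $\Lambda=\max(\lambda,\lambda^{-1})$ and $K=\Lambda^{|p-2|}$. The first term in the bracket is at most $\lambda^{-p}$. The second is at most $2\lambda^{-r}\Lambda^\varepsilon$, where
$$\varepsilon=\big(3^d|p-2|+2\big)\,r/q.$$
Choose $r=(1+p)/2$ if $\lambda\le1$, and $r=p+1$ if $\lambda>1$. Then choose $q>r$, depending only on $d$ and $p$, so that $\varepsilon\le|r-p|$. We conclude that
$$|\{\mathcal Cf>\lambda\}|\lesssim\lambda^{-p}m. \tag{10.3}$$

Let $E$ be a finite set of values of $t$, and let $G$ be a set of finite measure. The operator $f\mapsto\max_{t\in E}|P_tf|$ is continuous on $L^2$. The function $1_G$ is an $L^2$ limit of Schwartz functions $f$ with $\|f\|_\infty\le1$ and $\|f\|_1\le|G|$. So (10.3) shows that this operator is of restricted weak type $(p,p)$ for every $1<p<\infty$, uniformly in $E$.

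The Marcinkiewicz interpolation theorem [8] gives the strong type bounds. Monotone convergence in $E$ then proves Proposition 2.1 and completes the induction on $d$. ∎
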